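\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HL}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,{\rm d}}

\begin{document}

\title{Self-similar behaviour of isentropic gas flows with large data: convergence to N-waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the large time behaviour of the bounded entropy solutions of one-dimensional isentropic gas dynamics, for every adiabatic exponent $\gamma>1$, when the gas is initially in a uniform state outside a bounded interval. The disturbance may be arbitrarily large, may have infinite variation and may contain vacuum. We prove that it is $O(t^{-1/4})$ in $L^2$ and that, at this order, it is the sum of two N-waves. The decay comes from an interaction estimate valid up to the vacuum and from an approximate comparison principle. The profile is identified by means of the Young measures of a parabolically rescaled family of solutions, and this convergence is then improved to a strong convergence at fixed time.
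\end{abstract}

\section{Introduction}

Sonic booms, blast waves in a tube and bores in a channel share a well known feature: far from its source, the signal consists of a linear ramp bounded by shocks. The basic model for these phenomena is the isentropic Euler system
\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\partial_x m=0,\\[1mm]
\displaystyle\partial_t m+\partial_x\Big(\frac{m^2}{\rho}+\frac{\rho^\gamma}{\gamma}\Big)=0,
\end{cases}\qquad t>0,\;x\in\R .
\end{equation}
Here $\rho\geq0$ is the density, $m=\rho u$ is the momentum and $\gamma>1$. We are interested in localised disturbances of the state $(\rho,m)=(1,0)$. Any uniform state with positive density reduces to this one by a Galilean transformation and a change of units. The expected profiles are the N-waves of the Burgers equation,
$$
N_{\ell,r}(t,y)=\begin{cases} y/t&\text{if }-\sqrt{2\ell t}<y<\sqrt{2rt},\\ 0&\text{otherwise,}\end{cases}\qquad \ell,r\geq0 .
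$$

Lax \cite{Lax57} proved the convergence to N-waves for convex scalar laws and conjectured it for systems. For genuinely nonlinear pairs of conservation laws and data with small oscillation, the decay is due to Glimm and Lax \cite{GL} and the convergence to N-waves to DiPerna \cite{DP75}. Liu \cite{Liu} treated general systems with data of small variation. We refer to \cite{Daf} for an account of this theory. It follows individual waves and therefore needs a bound on the total variation, as do the decay results \cite{DP77,Asa}, which allow strong waves. No such bound is known for \eqref{euler} with general large data.

On the other hand, \eqref{euler} has a global entropy solution for all bounded data. This was proved with compensated compactness by DiPerna \cite{DP83}, Chen \cite{Chen}, Lions, Perthame and Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}. Chen and Frid \cite{CF1,CF2} studied the large time behaviour of such solutions with the scaling $(t,x)\mapsto(\lambda t,\lambda x)$, and obtained in particular the decay of periodic solutions. An N-wave has amplitude $t^{-1/2}$ and width $t^{1/2}$, so that it is invisible at that scale. To our knowledge, neither the sharp decay rate nor the profile of a large localised disturbance has been obtained. The purpose of this work is to provide both.

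Let us specify the class of solutions. Set $\theta=\frac{\gamma-1}2$, $c=\rho^\theta$ and $\alpha=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. Let $\varpi$ be the probability measure on $[-1,1]$ proportional to $(1-s^2)^\alpha\d s$. Each $\psi\in C^2(\R)$ generates a weak entropy pair (see \cite{LPT})
\begin{equation}\label{pairs}
\eta_\psi=\rho\int\psi\Big(u+\frac{sc}\theta\Big)\varpi({\rm d}s),\qquad
q_\psi=\rho\int(u+sc)\,\psi\Big(u+\frac{sc}\theta\Big)\varpi({\rm d}s).
\end{equation}
The choices $\psi(\xi)=1$, $\xi$ and $\xi^2/2$ give the mass, the momentum and the energy.

\begin{assumption}\label{ASS}
The pair $(\rho,m)$ is a weak solution of \eqref{euler} with initial data $(\rho_0,m_0)$, and:
\begin{itemize}
\item[(i)] it takes its values in $\K=\{0\leq\rho\leq L,\ |m|\leq L\rho\}$ for some $L\geq2$;
\item[(ii)] $(\rho_0,m_0)=(1,0)$ outside a bounded interval;
\item[(iii)] $\partial_t\eta_\psi+\partial_xq_\psi\leq0$ in $\mathcal D'((0,\infty)\times\R)$ for each convex $\psi\in C^2(\R)$. For $\psi=\xi^2/2$ this inequality holds up to $t=0$, with initial value $\eta_\psi(\rho_0,m_0)$.
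\end{itemize}
\end{assumption}

By the works quoted above, such a solution exists for every $\gamma>1$ and all data with bounded density and velocity that satisfy $(ii)$. Uniqueness is not needed below. We always use the representative that is weakly continuous in time, and we introduce the acoustic variables
$$
a_\pm=\frac{\gamma+1}4\big(m\pm(\rho-1)\big).
$$

\begin{theorem}[Convergence to N-waves]\label{MAIN}
Under Assumption \ref{ASS}, the functions $t\mapsto\max_x\int_x^\infty a_\pm(t,x')\d x'$ are nondecreasing and have finite limits $r_\pm$. Set
$$
\ell_\pm=r_\pm-\int_\R a_\pm(0,x)\d x\geq0,\qquad N_\pm(t,x)=N_{\ell_\pm,r_\pm}(t,x\mp t).
$$
Then, as $t\to\infty$,
\begin{equation}\label{conv}
t^{1/4}\|a_\pm(t)-N_\pm(t)\|_{L^2(\R)}\to0,\qquad
\sup_{x\in\R}\Big|\int_x^\infty(a_\pm-N_\pm)(t,x')\d x'\Big|\to0 .
\end{equation}
Moreover the relative energy $\eta_*=\frac{m^2}{2\rho}+\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)}$ satisfies
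\begin{equation}\label{energy}
\lim_{t\to\infty}\sqrt t\int_\R\eta_*(t,x)\d x=E_\infty:=\frac{8\sqrt2}{3(\gamma+1)^2}\sum_\pm\big(\ell_\pm^{3/2}+r_\pm^{3/2}\big).
\end{equation}
\end{theorem}

In the physical variables, \eqref{conv} says that
$$
\rho=1+\frac{2(N_+-N_-)}{\gamma+1}+o(t^{-1/4}),\qquad m=\frac{2(N_++N_-)}{\gamma+1}+o(t^{-1/4})\quad\text{in }L^2(\R).
$$
The norms $\|N_\pm(t)\|_{L^2}$ are multiples of $t^{-1/4}$. This rate is thus attained as soon as the excess mass or the total momentum is nonzero. Note that \eqref{conv} implies the convergence in $L^1$ on every window of length $O(\sqrt t)$. We do not prove the convergence in $L^1(\R)$ or the decay in $L^\infty$, which are known for small data.

Our strategy is borrowed from Ducrot and Genadot \cite{DG}, who consider a linear non-local equation with time delay. Their equation, like ours, is not invariant under the parabolic scaling. They rescale it nevertheless, in a frame that follows the mass, and identify the limit in the time averaged sense of Young measures. They then reach a fixed time through compactness in a Sobolev space of negative order. Sections \ref{S-young} and \ref{S-end} carry out this programme in the two sonic frames, with the uniform norm of the primitive as the norm of negative order.

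In \cite{DG} the rescaled solutions are probability measures, so that they are bounded from the start. Here the corresponding bound is the main difficulty, and it occupies Sections \ref{S-entropy} and \ref{S-decay}. Several of the tools used there are known. The interaction identity goes back to Tartar and Varadhan (see \cite{Tar,GP}). Ancona, Marconi and Talamini have used estimates of this type for bounded solutions of strictly hyperbolic pairs. Convex entropies that favour one Riemann invariant are due to Lax \cite{Lax71}, and the sign of the quadratic flux $Q$ below was exploited by Sideris \cite{Sid}. The identification of the limit from an $L^4$ bound and one entropy follows \cite{DOW,GO}. The new points are a combination of interactions that is coercive on the whole of $\K$ (Claim \ref{CL}) and a comparison principle with polynomially small errors (Lemma \ref{LE-step}).

We close this introduction with an example. For $\gamma=2$, \eqref{euler} is the shallow water system and $\rho$ is the depth. Consider still water of unit depth that floods a dry bed $[-1,1]$, that is $\rho_0={\bf 1}_{\{|x|>1\}}$ and $m_0=0$. Theorem \ref{MAIN} shows that every entropy solution behaves like $\rho\approx1+\frac23(N_+-N_-)$, with $\ell_+-r_+=r_--\ell_-=\frac32$. Its energy decays exactly like $t^{-1/2}$.

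\section{Entropies and space-time estimates}\label{S-entropy}

We write $U=(\rho-1,m)$, $a=a_+$ and $b=a_-$. The constants $C$, and those hidden in $O(\cdot)$, depend only on $\gamma$, $L$ and the support of $U(0)$. The reflection $(x,m)\mapsto(-x,-m)$ preserves Assumption \ref{ASS} and exchanges $a$ and $-b$. Hence every statement about $a$ has a counterpart for $b$.

System \eqref{euler} is equivalent to
$$
\partial_ta_\pm\pm\partial_xa_\pm+\partial_xQ=0,\qquad Q=\frac{\gamma+1}4\Big(\frac{m^2}\rho+\frac{\rho^\gamma-1}\gamma-(\rho-1)\Big).
$$
On $\K$, both $Q$ and $\eta_*$ lie between $C^{-1}|U|^2$ and $C|U|^2$. With $\beta=\frac{3-\gamma}{\gamma+1}$ one has
\begin{equation}\label{Q}
Q=\tfrac12a^2+\beta ab+\tfrac12b^2+O(|U|^3),\qquad \eta_*=\tfrac12|U|^2+O(|U|^3).
\end{equation}

From now on the pairs \eqref{pairs} are normalised. This means that we subtract an affine function from $\psi$, and constants from $\eta_\psi$ and $q_\psi$, so that both are $O(|U|^2)$. The distribution $\mu_\psi=-(\partial_t\eta_\psi+\partial_xq_\psi)$ is unchanged. For $\psi=\xi^2/2$ we obtain $\eta_*$, its flux $q_*$ and a measure $\mu\geq0$. Let $\Xi$ be a compact interval that contains $u\pm c/\theta$ for all states in $\K$. Assumption \ref{ASS}$(iii)$ gives, for $A\geq0$,
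\begin{equation}\label{sign}
\psi''\geq-A\text{ on }\Xi\ \Longrightarrow\ \mu_\psi\geq-A\mu .
\end{equation}
In particular $|\mu_\psi|\leq\|\psi''\|_{L^\infty(\Xi)}\,\mu$.

The function $t\mapsto\int\eta_*\d x$ agrees almost everywhere with a bounded, nonincreasing and right continuous function $E$. Using also weak lower semicontinuity, one has for every $t>0$
$$
\int\eta_*(t,x)\d x\leq E(t),\qquad\mu\big((t,\infty)\times\R\big)\leq E(t).
$$
Our first goal is to bound the nondecreasing function
$$
J(t)=1+\sup_{1\leq s\leq t}\frac1{\sqrt s}\int_0^sE(s')\d s',\qquad t\geq1 .
$$
For the moment, the monotonicity of $E$ only gives, for $1\leq s\leq t$,
\begin{equation}\label{J}
E(s)\leq\frac{J(s)}{\sqrt s},\qquad J(t)\leq\sqrt{\frac ts}\,J(s),\qquad J(t)\leq C\sqrt t .
\end{equation}

We work in the variables $(t,y)$, $y=x-t$, in which the flux of an entropy is $j=q-\eta$. Since $|q_*|\leq C\eta_*$, the energy inequality provides $C_0$ such that $U$ and $\mu$ are supported in $\{|y|\leq C_0\max(1,t)\}$. Define
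$$
g(t,y)=\int_y^\infty a(t,y')\d y',\qquad h(t,y)=g(t,y)-g(0,y),\qquad\mathfrak m=\int_\R a(0,y)\d y .
$$
The function $g$ is Lipschitz continuous, and
\begin{equation}\label{g}
\partial_yg=-a,\qquad\partial_tg=Q\geq0 .
\end{equation}
Thus $h(t,\cdot)$ is nonnegative. It has compact support, and $g(0,y)=\mathfrak m{\bf 1}_{\{y<0\}}$ for $|y|\geq C_0$.

\begin{lemma}\label{LE-g}
For $t\geq1$ one has
$$
\int h(t)\d y\leq CJ(t)\sqrt t,\qquad\|g(t)\|_\infty\leq CJ(t)^{2/3},\qquad\int h(t)^{1/2}|\partial_yh(t)|\d y\leq CJ(t).
$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{g}. Since $\partial_yh=a(0)-a(t)$, we get
$$
\|h\|_\infty^{3/2}\leq\int h^{1/2}|\partial_yh|\leq\|h\|_1^{1/2}\|a(t)\|_2+\|h\|_\infty^{1/2}\|a(0)\|_1\leq CJ(t)+C\|h\|_\infty^{1/2}.
$$
The two other bounds follow.
\end{proof}

The interaction between the two waves and the higher order terms will be measured by
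$$
D=a^2b^2+|U|^6 .
$$
The next lemma provides almost convex entropies that imitate the Burgers pair $(a^2/2,a^3/3)$.

\begin{lemma}\label{LE-entropy}
Set $k=\alpha+3$. For each small $\eps>0$ there is a pair $(\eta^\eps,j^\eps)$ such that, with $K=\eps^{-k}$,
\begin{equation}\label{e0}
-CK\mu\leq\partial_t\eta^\eps+\partial_yj^\eps\leq C\eps\mu,
\end{equation}
and, uniformly on $\K$ and in $\eps$,
\begin{align}
\eta^\eps&=\tfrac12a^2+O\big(K(|a||U|^2+|U|^4)\big),\label{e1}\\
j^\eps&=\tfrac13a^3+\tfrac\beta2a^2b+O(K|U|^4),\label{e2}\\
aj^\eps-Q\eta^\eps&=\tfrac1{12}a^4+O\big(K(a^2\sqrt D+D)\big).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
Let $w=u+c/\theta$ and $z=u-c/\theta$. At $U=0$, ${\rm d}w$ and ${\rm d}z$ are positive multiples of ${\rm d}a$ and ${\rm d}b$. Write the entropy in \eqref{pairs} as $\rho\Psi(v,u)$ with $v=1/\rho$. Its Hessian in $(\rho,m)$ is the quadratic form $\rho\nabla^2\Psi[({\rm d}v,{\rm d}u)]$. An integration by parts in $s$ gives $\Psi_{vv}=(\rho c)^2\Psi_{uu}$, and therefore
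\begin{equation}\label{hess}
\begin{gathered}
\nabla^2\eta_\psi=\frac\rho2\big(H_+\,{\rm d}w^2+H_-\,{\rm d}z^2\big),\\
H_\pm=\int(1\pm s)\,\psi''\Big(\frac{1+s}2w+\frac{1-s}2z\Big)\varpi({\rm d}s).
\end{gathered}
\end{equation}

Fix a nonzero $\chi\in C_c^\infty(1,2)$ with $\chi\geq0$. Set $f_\eps(s)=A_\eps\chi(\frac{1-s}\eps)$, where $A_\eps\leq C\eps^{-1-\alpha}$ is such that $\int f_\eps\d\varpi=1$. The integrals $\int(1-s)f_\eps\d\varpi$ and $\int(1-s)^2f_\eps'\d\varpi$ are $O(\eps)$. Choosing first $c_1=O(\eps)$ and then $c_0=O(\eps)$, we obtain a function $f=f_\eps+c_0+c_1s$ with
$$
\int(1-s)^2f'\d\varpi=0,\qquad\int(1-s)f\d\varpi=0,\qquad\int(1+s)f\d\varpi=2+O(\eps).
$$
Take $\psi''(\xi)=c_2f(\theta\xi)$. Then $H_-=\partial_zH_-=0$ at $U=0$. We choose $c_2\in(0,C]$ so that the quadratic part of $\eta^\eps:=\eta_\psi$ is $a^2/2$. Since $\psi''\geq-C\eps$ on $\Xi$ and $\|\psi''\|_{C^2(\Xi)}\leq CK$, \eqref{e0} follows from \eqref{sign}.

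As $|\eta^\eps|+|j^\eps|\leq CK$ on $\K$, it suffices to prove \eqref{e1} and \eqref{e2} near $U=0$, where the $C^4$ norm of $\eta^\eps$ is $O(K)$. On the line $a=0$ one has $\partial_bw=O(b)$, and hence $H_-=O(Kb^2)$. By \eqref{hess}, $\partial_b^2\eta^\eps=O(Kb^2)$ on this line. The Taylor expansion of $\eta^\eps$ thus contains no term $b^3$, which proves \eqref{e1}.

The compatibility relation between an entropy and its flux reads
$$
{\rm d}j^\eps=(\partial_a\eta^\eps+\partial_b\eta^\eps)\,{\rm d}Q-2\,\partial_b\eta^\eps\,{\rm d}b .
$$
It gives $j^\eps=O(Kb^4)$ on the line $a=0$, and $\partial_aj^\eps=a(a+\beta b)+O(K|U|^3)$. This proves \eqref{e2}.

Finally, by \eqref{Q}, \eqref{e1} and \eqref{e2}, the error in \eqref{e3} is at most
$$
CK\big(a^2|ab|+a^2b^2+|a|^5+|a|b^4+|U|^6\big).
$$
We conclude with $|a|^5\leq Ca^2\sqrt D$ and $|a|b^4=|ab||b|^3\leq CD$.
\end{proof}

We can now state the estimates on which the rest of the paper is based.

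\begin{proposition}[Space-time estimates]\label{PR-st}
For $1\leq T\leq T'$ one has
\begin{align}
\int_T^\infty\!\!\int D&\leq CE(T)^2,\label{st6}\\
\int_T^{T'}\!\!\int|U|^4&\leq CJ(T')^{2/3}E(T),\label{st4}\\
\int_T^{T'}\!\!\int|U|^3&\leq CJ(T')^{1/3}\sqrt{T'}\,E(T)\leq C\,T'^{2/3}E(T).\label{st3}
\end{align}
\end{proposition}

The proof uses an algebraic fact, which is established in Appendix \ref{AP-alg}.

\begin{claim}\label{CL}
There are two functions $\Delta_1,\Delta_2$ of the form $\eta_\psi q_{\tilde\psi}-\eta_{\tilde\psi}q_\psi$, built from normalised pairs, such that $D\leq C(\Delta_1+\Delta_2)$ on $\K$.
\end{claim}

\begin{proof}[Proof of Proposition \ref{PR-st}]
Consider two bounded pairs with bounded support in $(T,T')\times\R$ such that $\partial_t\eta_i+\partial_yj_i=-\mu_i$, where the measures $\mu_i$ have finite mass $\|\mu_i\|$. Set $\Phi=\int_y^\infty\eta_1$. For smooth pairs one has
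$$
\frac{\rm d}{{\rm d}t}\int\Phi\eta_2=-\int(\eta_1j_2-\eta_2j_1)-\int\Phi\mu_2-\int\eta_2\Big(\int_y^\infty\mu_1\Big).
$$
By mollification, we deduce in the general case that
\begin{equation}\label{inter}
\Big|\int_T^{T'}\!\!\int(\eta_1j_2-\eta_2j_1)\Big|\leq\|\Phi\|_\infty\big(2\|\eta_2\|_{L^\infty L^1}+\|\mu_2\|\big)+\|\eta_2\|_{L^\infty L^1}\|\mu_1\|.
\end{equation}
For two fixed normalised entropy pairs, $\eta_1j_2-\eta_2j_1=\eta_1q_2-\eta_2q_1$ and each norm on the right is at most $CE(T)$. Hence \eqref{st6} follows from Claim \ref{CL}.

Next apply \eqref{inter} to $(a,Q)$ and $(\eta^\eps,j^\eps)$, with $\eps$ fixed. Here $\Phi=g$ and $\mu_1=0$. By \eqref{e3}, the integrand is at least $\frac1{24}a^4-CD$. Lemma \ref{LE-g} and \eqref{st6} give $\iint a^4\leq CJ(T')^{2/3}E(T)$, and \eqref{st4} follows by reflection. The Cauchy--Schwarz inequality and \eqref{J} then give \eqref{st3}.
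\end{proof}

\section{Decay and localisation of the energy}\label{S-decay}

This section provides the bounds needed to rescale the solution.

\begin{theorem}[Decay and localisation]\label{TH-decay}
One has $\|g(t)\|_\infty\leq C$ and $E(t)\leq Ct^{-1/2}$ for $t\geq1$. Moreover there are $R,\sigma>0$ such that, for all large $t$,
\begin{equation}\label{loc}
\sup_{|y|\geq R\sqrt t}h(t,y)\leq Ct^{-\sigma},\qquad\int_0^t\!\!\int_{|y|\geq R\sqrt t}a^2\leq Ct^{1/2-\sigma}.
\end{equation}
\end{theorem}

Its proof is given in Section \ref{S-iter}, after two preliminary studies. We fix the exponents
$$
\kappa=\frac1{3(k+2)},\qquad\delta=\frac\kappa{8(k+1)} .
$$
Since \eqref{e0} is an inequality between measures, it may be tested against nonnegative Lipschitz functions.

\subsection{Energy far from the sonic line}

\begin{lemma}\label{LE-far}
For $t\geq1$ one has
\begin{equation}\label{far1}
\int_0^t\!\!\int_{|y|\geq s^{1-\kappa}}a^2(s,y)\d y\d s\leq CJ(t)\,t^{(1-\kappa)/2}.
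\end{equation}
If $d\geq t^{1-\kappa}$ and $I$ is an interval of length at most $d$, then
\begin{equation}\label{far2}
\int_0^t\!\!\int_Ib^2\d y\d s+\int_{I\cap\{|y|\geq t^{1-\kappa}\}}h(t,y)\d y\leq CJ(t)\sqrt d .
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ be large, and set $Y=t^{1-\kappa}$, $T=Y/(2C_0)$ and $\eps=t^{-\kappa}$. Let $\varphi(y)\in[0,1]$ vanish for $|y|\leq Y/2$ and be equal to $1$ for $|y|\geq Y$, with $|\varphi'|\leq2/Y$. Up to time $T$, $\varphi$ vanishes on the supports of $U$ and $\mu$. Testing \eqref{e0} against $(2t-s)_+\varphi(y)$ gives
$$
\int_T^{2t}\!\!\int\varphi\eta^\eps\leq Ct\Big(\eps E(T)+\frac1Y\int_T^{2t}\!\!\int|j^\eps|\Big).
$$
Both $j^\eps$ and $\eta^\eps-a^2/2$ are $O(K|U|^3)$. Hence \eqref{st3} yields
$$
\int_t^{2t}\!\!\int_{|y|\geq Y}a^2\leq CtE(T)\Big(\eps+\frac{Kt^{2/3}}Y\Big)\leq Ct^{1-\kappa}E(T)\leq CJ(t)\,t^{(1-\kappa)/2}.
$$
We used the definition of $\kappa$ and \eqref{J}. A dyadic summation proves \eqref{far1}.

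By reflection, the integral of $b^2$ over $\{s\leq t,\ |y+2s|\geq s^{1-\kappa}\}$ obeys the same bound. At the remaining points of $(0,t)\times I$, the time $s$ belongs to an interval of length at most $2d$. As $E$ is nonincreasing, these points contribute at most $C\int_0^{\min(t,2d)}E\leq CJ(t)\sqrt d$. This bounds the first term in \eqref{far2}. The second one is then bounded by means of \eqref{far1} and $\partial_th\leq C(a^2+b^2)$.
\end{proof}

Since $a^2\leq C\partial_th$, \eqref{far1} also implies
\begin{equation}\label{total}
\int_0^t\!\!\int a^2\leq C\int_{|y|\leq t^{1-\kappa}}h(t,y)\d y+CJ(t)\,t^{(1-\kappa)/2}.
\end{equation}

\subsection{An approximate comparison principle}

For a bounded continuous function $f$, define
$$
\HL_tf(y)=\max_{y'\in\R}\Big\{f(y')-\frac{(y-y')^2}{32t}\Big\}.
$$
The properties of this operator are collected in Lemma \ref{LE-HL} of Appendix \ref{AP-tools}. Given $T_0\geq1$, we compare $g$ for $t\geq T_0$ with the barrier
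$$
B(t)=\HL_t[g(T_0)].
$$
Note that $B(t)\geq g(T_0)\geq g(0)$. Moreover $B(t)\leq\HL_{2t}[g(0)]+\HL_{2t}[h(T_0)]$, and $\HL_{2t}[g(0)]-g(0)$ is bounded and supported in $\{|y|\leq C\sqrt t\}$. Lemmas \ref{LE-g} and \ref{LE-HL} therefore give
\begin{equation}\label{B}
\int\big(B(t)-g(0)\big)\d y\leq CJ(T_0)\sqrt t,\qquad\|\partial_yB(t)\|_2^2\leq\frac{CJ(T_0)}{\sqrt t}.
\end{equation}
The failure of the comparison is measured by
$$
X(t)=\frac1{\sqrt t}\int_{|y|\leq t^{1-\kappa}}(g-B)_+(t,y)\d y,\qquad X(T_0)=0 .
$$

\begin{lemma}\label{LE-step}
If $T_0$ is large and $T_0\leq T\leq T'\leq T^{1+\delta}$, then
$$
X(T')\leq C\sqrt{J(T)X(T)}+CJ(T)\,T^{-\delta},
$$
where $C$ does not depend on $T_0$, $T$ or $T'$.
\end{lemma}

\begin{proof}
Write $J=J(T)$, $\E=J/\sqrt T$, $\Lambda=T'/T\leq T^\delta$ and $Y=T'^{1-\kappa}$. Then
\begin{equation}\label{par}
E(T)\leq\E,\qquad J(T')\leq\sqrt\Lambda\,J,\qquad Y/T\leq T^{\delta-\kappa}\leq T^{-4\delta}.
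\end{equation}
For $i=1,2$, let $\omega_i(y)\in[0,1]$ be equal to $1$ for $|y|\leq iY$ and to $0$ for $|y|\geq(i+1)Y$, with $|\omega_i'|\leq1/Y$.

\medskip\noindent{\bf Step 1: a barrier for the excess.}
Set $e=\omega_2\,(g-B)_+(T)$, so that $0\leq e\leq h(T)$. By Lemma \ref{LE-g} and \eqref{far2},
$$
\|e\|_\infty\leq CJ^{2/3},\qquad\|e\|_1\leq CT\E,\qquad\|e\|_1\leq\sqrt T\,X(T)+CJ\sqrt Y .
$$
By \eqref{B} and $J\leq C\sqrt T$, one also has $\|e'\|_2^2\leq C(\E+J^{4/3}/Y)\leq C\E$. Lemma \ref{LE-HL}$(ii)$ and \eqref{par} yield
\begin{equation}\label{step1}
\int\HL_{T'}e\d y\leq C\sqrt{T'\E\|e\|_1}\leq C\sqrt{T'}\Big(\sqrt{JX(T)}+JT^{-\delta}\Big).
\end{equation}
On $[T,T']\times\R$ we define
$$
G=\E T^{\kappa/2}+\HL_te,\qquad Z=\frac{g-B}G,\qquad\varphi=\omega_1\min\{(Z-1)_+,1\}.
$$
The function $\varphi$ is Lipschitz continuous and vanishes at time $T$.

\medskip\noindent{\bf Step 2: the energy above the barrier.}
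Take $\eps=T^{-2\delta}$ and write $(\eta,j)=(\eta^\eps,j^\eps)$. Testing \eqref{e0} against $(T'-t)\varphi$ gives
\begin{equation}\label{test}
\int_T^{T'}\!\!\int\eta\varphi\leq CT'\eps\E+\int_T^{T'}\!\!\int(T'-t)\big(\eta\,\partial_t\varphi+j\,\partial_y\varphi\big).
\end{equation}
Set $S=\partial_tB+Z\partial_tG$ and $P=\partial_yB+Z\partial_yG$. By \eqref{g}, almost everywhere,
$$
\eta\,\partial_t\varphi+j\,\partial_y\varphi\leq\frac{|j|}Y+\frac{\omega_1}G{\bf 1}_{\{1<Z<2\}}W,\qquad W=\eta(Q-S)-j(a+P).
$$
Where $1<Z<2$, Lemma \ref{LE-HL}$(i)$ shows that
$$
2P^2\leq8\big((\partial_yB)^2+Z(\partial_yG)^2\big)=S\leq CJ^{2/3}/T .
$$
On this set, \eqref{e1}--\eqref{e3} give
\begin{align*}
W\leq{}&-\Big(\frac{a^4}{12}+\frac{a^3P}3+a^2P^2\Big)+CK\big(a^2\sqrt D+D\big)+C|aP|\sqrt D\\
&+CK\big(|U|^3S+|U|^4|P|\big).
\end{align*}
The first bracket is at least $\frac1{36}a^4+\frac12a^2P^2$. Young's inequality then leads to
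$$
W\leq CK^2D+CK\Big(\frac{J^{2/3}}T|U|^3+\frac{J^{1/3}}{\sqrt T}|U|^4\Big).
$$
By Proposition \ref{PR-st} and \eqref{par}, the integral of the right hand side over $[T,T']\times\R$ is at most $CK^2\Lambda\E^2$. We insert this bound and $G\geq\E T^{\kappa/2}$ in \eqref{test}. The integrals of $|j|$ and $|\eta-a^2/2|$ are at most $CKT'^{2/3}\E$, by \eqref{st3}. Hence
$$
\int_T^{T'}\!\!\int a^2\varphi\leq CT'\E\Big(\eps+K^2\Lambda T^{-\kappa/2}+KT^{\kappa-1/3}\Big).
$$
Since $K=T^{2k\delta}$, each term in the bracket is at most $T^{-2\delta}$. We arrive at
\begin{equation}\label{step2}
\int_T^{T'}\!\!\int a^2\varphi\leq CJ\sqrt{T'}\,T^{-\delta}.
\end{equation}

\noindent{\bf Step 3: conclusion.}
For $|y|\leq Y$, the function $(g-B-2G)_+$ vanishes at time $T$. As $B$ and $G$ are nondecreasing in time, its time derivative is at most $Q{\bf 1}_{\{Z>2\}}\leq C(a^2\varphi+b^2)$. Therefore
$$
\sqrt{T'}X(T')\leq2\int\HL_{T'}e\d y+4\E T^{\kappa/2}Y+C\int_T^{T'}\!\!\int a^2\varphi+C\int_T^{T'}\!\!\int_{|y|\leq Y}b^2 .
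$$
The first and third terms are bounded in \eqref{step1} and \eqref{step2}. The second one is at most $4J\sqrt T\,T^{\delta-\kappa/2}$. The last one is at most $CJ\sqrt{\Lambda Y}$, by \eqref{far2}. In view of \eqref{par}, both are at most $CJ\sqrt{T'}\,T^{-\delta}$.
\end{proof}

\subsection{Proof of Theorem \ref{TH-decay}}\label{S-iter}

We use Lemma \ref{LE-step} twice. The first use gives the decay up to a logarithm, and the second one removes this loss.

Let $T$ be large, $T_0=T$ and $t\in[T,T^{1+\delta}]$. Lemma \ref{LE-step} and \eqref{B} show that $\int_{|y|\leq t^{1-\kappa}}h(t)\leq CJ(T)\sqrt t$. Besides, $J(t)t^{-\kappa/2}\leq J(T)$ by \eqref{J}. Thus \eqref{total} and its counterpart for $b$ give $\int_0^tE\leq CJ(T)\sqrt t$. This means that $J(T^{1+\delta})\leq CJ(T)$, and an iteration yields
\begin{equation}\label{log}
J(t)\leq C(\log t)^C,\qquad t\geq3 .
\end{equation}

Now let $t$ be large and $T_0=t^{1/3}$. We go from $T_0$ to $t$ with $n$ applications of Lemma \ref{LE-step}, where $n$ depends only on $\delta$. Since $X(T_0)=0$, an induction gives $X(t)\leq CJ(t)\,T_0^{-\delta2^{-n}}$. Set $f=(g-B)_+(t)\leq h(t)$. Using \eqref{log} and \eqref{far2}, we find $\sigma\in(0,\kappa/8)$ such that
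\begin{equation}\label{f}
\int_{|y|\leq t^{1-\kappa}}f\d y+\int_If\d y\leq Ct^{1/2-4\sigma}
\end{equation}
for every interval $I$ of length $\sqrt t$. Since $\|f'\|_2^2\leq CJ(t)/\sqrt t$, it follows that
$$
\max_If^{3/2}\leq\Big(\frac1{\sqrt t}\int_If\Big)^{3/2}+\frac32\Big(\int_If\Big)^{1/2}\|f'\|_2\leq Ct^{-3\sigma/2}.
$$
Hence $g(t)\leq B(t)+Ct^{-\sigma}$ on $\R$, and in particular
$$
\max g(t)\leq\max g(t^{1/3})+Ct^{-\sigma}.
$$
These errors are summable along $t_i=t_0^{3^i}$. As $g$ is nondecreasing in time, it is bounded.

Consequently $B$ is bounded uniformly in $T_0$, and the maximum that defines $B(t,y)$ is reached within a distance $C\sqrt t$ of $y$. Since $g(t^{1/3},y)=\mathfrak m{\bf 1}_{\{y<0\}}$ for $|y|\geq C_0t^{1/3}$, there is $R$ such that $B(t,y)=g(0,y)$ for $|y|\geq R\sqrt t$. In this region $h(t)=f$. The first bound in \eqref{loc} follows, and the second one is a consequence of \eqref{f}, \eqref{far1}, \eqref{log} and $a^2\leq C\partial_th$. Finally
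$$
\int_0^t\!\!\int_{|y|\leq R\sqrt t}a^2\leq C\int_{|y|\leq R\sqrt t}h(t)\d y\leq C\sqrt t .
$$
Together with \eqref{loc} and the reflection, this shows that $J$ is bounded. The theorem follows from \eqref{J}.

\section{Self-similar rescaling and identification of the profile}\label{S-young}

For $\lambda\geq1$ we consider the rescaled family
$$
a^\lambda(t,y)=\lambda a(\lambda^2t,\lambda y),\qquad g^\lambda(t,y)=g(\lambda^2t,\lambda y),
$$
and we define $b^\lambda$ and $U^\lambda$ like $a^\lambda$. By \eqref{g} and Theorem \ref{TH-decay}, $\max g(t)$ increases to a finite limit $r\geq\max(0,\mathfrak m)$. We set $N=N_{r-\mathfrak m,r}$.

\begin{theorem}[Convergence of the rescaled family]\label{TH-young}
Let $0<s<t$. As $\lambda\to\infty$, one has $a^\lambda\to N$ in $L^2((s,t)\times\R)$, and $g^\lambda(t,y)\to\int_y^\infty N(t,y')\d y'$ uniformly for $y\in\R$.
\end{theorem}

\begin{proof}
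It suffices to prove these limits along a subsequence of any sequence $\lambda\to\infty$. We do not relabel the subsequences, and ``loc'' refers to $(0,\infty)\times\R$.

\medskip\noindent{\bf Step 0: compactness.}
Let $Q^\lambda=\lambda^2Q$ and $D^\lambda=\lambda^4D$, evaluated at $(\lambda^2t,\lambda y)$. Theorem \ref{TH-decay} and Proposition \ref{PR-st} give, for $\lambda^2s\geq1$,
\begin{equation}\label{resc}
\|U^\lambda(s)\|_2^2+\int_s^\infty\!\!\int|U^\lambda|^4\leq\frac C{\sqrt s},\qquad\int_s^\infty\!\!\int D^\lambda\leq\frac C{\lambda s}.
\end{equation}
By \eqref{far2}, the integral of $(b^\lambda)^2$ over a fixed compact set is $O(\lambda^{-\kappa})$.

Along a subsequence, $a^\lambda$ generates a Young measure $\nu_{t,y}$ (see Appendix \ref{AP-tools}), whose moments are denoted by $\langle\xi^i\rangle$. For $t\geq s$, $\partial_yg^\lambda=-a^\lambda$ is bounded in $L^\infty_tL^2_y$ and $\partial_tg^\lambda=Q^\lambda$ is bounded in $L^\infty_tL^1_y$. The family $g^\lambda$ is therefore bounded and equicontinuous there. We may assume that it converges locally uniformly to a function $\bar g$. By \eqref{loc} the convergence is uniform in $y\in\R$, and for each $t>0$
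\begin{equation}\label{trace}
\max\bar g(t)=r,\qquad\bar g(t,y)=\mathfrak m{\bf 1}_{\{y<0\}}\ \text{ for }|y|\geq R\sqrt t .
\end{equation}

\noindent{\bf Step 1: the limit equations.}
Fix $\eps$, and let $\eta^\lambda=\lambda^2\eta^\eps$ and $j^\lambda=\lambda^3j^\eps$, evaluated at $(\lambda^2t,\lambda y)$. By \eqref{Q}, \eqref{e1}--\eqref{e3} and Step 0, the four functions
$$
Q^\lambda-\tfrac12(a^\lambda)^2,\quad\eta^\lambda-\tfrac12(a^\lambda)^2,\quad j^\lambda-\tfrac13(a^\lambda)^3,\quad a^\lambda j^\lambda-Q^\lambda\eta^\lambda-\tfrac1{12}(a^\lambda)^4
$$
tend to $0$ in $L^1_{\rm loc}$. By \eqref{e0}, the measure $\mu^\lambda=-(\partial_t\eta^\lambda+\partial_yj^\lambda)$ has mass at most $CK\lambda E(\lambda^2s)\leq CK/\sqrt s$ in $\{t>s\}$. Its negative part has mass at most $C\eps/\sqrt s$ there. In the limit we obtain
\begin{equation}\label{lim}
\partial_y\bar g=-\langle\xi\rangle,\qquad\partial_t\bar g=\tfrac12\langle\xi^2\rangle,\qquad\tfrac12\partial_t\langle\xi^2\rangle+\tfrac13\partial_y\langle\xi^3\rangle=-\bar\mu,
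\end{equation}
where $\bar\mu$ is the vague limit of $\mu^\lambda$. The last equation shows that $\bar\mu$ does not depend on $\eps$. Hence $\bar\mu\geq0$.

\medskip\noindent{\bf Step 2: reduction of the Young measure.}
Let $\varphi\geq0$ be smooth with compact support in $(0,\infty)\times\R$. Using $\varphi g^\lambda$ as a test function, we get
$$
\iint\varphi\,(a^\lambda j^\lambda-Q^\lambda\eta^\lambda)=\iint g^\lambda\big(\eta^\lambda\partial_t\varphi+j^\lambda\partial_y\varphi\big)-\iint\varphi g^\lambda\d\mu^\lambda .
$$
The right hand side passes to the limit because $g^\lambda$ converges uniformly. On the other hand, the last equation in \eqref{lim} may be tested against $\varphi\bar g$, by mollification. Indeed $\bar g$ is continuous, $\partial_t\bar g$ and $\langle\xi^2\rangle$ belong to $L^2_{\rm loc}$, $\partial_y\bar g\in L^4_{\rm loc}$ and $\langle\xi^3\rangle\in L^{4/3}_{\rm loc}$. Comparing the two identities, we find
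$$
\frac1{12}\iint\varphi\langle\xi^4\rangle\leq\frac1{12}\lim_{\lambda\to\infty}\iint\varphi\,(a^\lambda)^4=\iint\varphi\Big(\frac13\langle\xi\rangle\langle\xi^3\rangle-\frac14\langle\xi^2\rangle^2\Big).
$$
Thus, almost everywhere,
$$
\frac12\iint(\xi-\xi')^4\,\nu({\rm d}\xi)\,\nu({\rm d}\xi')=\langle\xi^4\rangle-4\langle\xi\rangle\langle\xi^3\rangle+3\langle\xi^2\rangle^2\leq0 .
$$
The measure $\nu$ is therefore the Dirac mass at $\bar a=-\partial_y\bar g$, and $a^\lambda\to\bar a$ in $L^2_{\rm loc}$. By \eqref{loc}, the convergence holds in $L^2((s,t)\times\R)$.

\medskip\noindent{\bf Step 3: identification.}
In view of \eqref{lim} and $\bar\mu\geq0$, Theorem \ref{TH-DOW} applies to $\bar g$ and gives
$$
\bar g(t,y)=\max_{y'}\Big\{\bar g(s,y')-\frac{(y-y')^2}{2(t-s)}\Big\},\qquad0<s<t .
$$
By \eqref{trace}, the value $r$ is reached by $\bar g(s)$ in $\{|y'|\leq R\sqrt s\}$. Letting $s\to0$ and using $r\geq\max(0,\mathfrak m)$, we obtain
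$$
\bar g(t,y)=\max\Big\{r-\frac{y^2}{2t},\ \mathfrak m{\bf 1}_{\{y<0\}}\Big\}.
$$
This means that $\bar a=N$.
\end{proof}

\section{Proof of Theorem \ref{MAIN}}\label{S-end}

We return to the variable $x$. Theorem \ref{TH-young} and its reflection give the second limit in \eqref{conv}. They also give the first one in a time averaged sense, and it remains to obtain it at fixed time.

Recall that $\frac12|U|^2=\frac4{(\gamma+1)^2}(a_+^2+a_-^2)$ and that $\|N_{\ell,r}(t)\|_2^2=\frac{2\sqrt2}{3\sqrt t}(\ell^{3/2}+r^{3/2})$. By \eqref{Q}, \eqref{resc} and Theorem \ref{TH-young},
$$
\lim_{\lambda\to\infty}\int_s^t\lambda E(\lambda^2\tau)\d\tau=\int_s^t\frac{E_\infty}{\sqrt\tau}\d\tau,\qquad0<s<t .
$$
Since $E$ is nonincreasing, $\lambda E(\lambda^2)$ lies between the averages of $\lambda E(\lambda^2\tau)$ over $(1,1+\eps)$ and over $(1-\eps,1)$. Therefore $\sqrt t\,E(t)\to E_\infty$.

Let $V=\frac2{\gamma+1}(N_+-N_-,N_++N_-)$. Then $\|V(t)\|_\infty=O(t^{-1/2})$, $\|V(t)\|_2=O(t^{-1/4})$ and $\sqrt t\int\eta_*(V)\d x\to E_\infty$. The family $a^\lambda(1)$ is bounded in $L^2$ and its primitives converge uniformly. Hence it converges weakly in $L^2$ to $N(1)$, and the same holds for the other wave. As $\nabla\eta_*(V)=V+O(|V|^2)$, this gives
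$$
\int\nabla\eta_*(V)\cdot(U-V)\d x=o(t^{-1/2}).
$$
The function $\eta_*$ is uniformly convex near $U=0$, and it is continuous and positive on the rest of $\K$. Thus, when $V$ is small,
$$
C^{-1}|U-V|^2\leq\eta_*(U)-\eta_*(V)-\nabla\eta_*(V)\cdot(U-V).
$$
Integrating this inequality, we obtain
$$
C^{-1}\sqrt t\,\|U(t)-V(t)\|_2^2+E_\infty+o(1)\leq\sqrt t\int\eta_*(U(t))\d x\leq\sqrt t\,E(t)=E_\infty+o(1).
$$
This proves \eqref{energy} and the first limit in \eqref{conv}.

\appendix

\section{Young measures and Hopf--Lax formulas}\label{AP-tools}

We use Young measures in the following form (see \cite{Ball}). A bounded sequence $(a_n)$ in $L^4_{\rm loc}$ has a subsequence and a measurable family of probability measures $\nu$ such that $a_n^i$ converges weakly in $L^{4/i}_{\rm loc}$ to $\langle\xi^i\rangle=\int\xi^i\,\nu({\rm d}\xi)$ for $i=1,2,3$. One has $\int\varphi\langle\xi^4\rangle\leq\liminf\int\varphi a_n^4$ for every test function $\varphi\geq0$. If $\nu$ is a Dirac mass almost everywhere, then the subsequence converges strongly in $L^2_{\rm loc}$.

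The next statement is due to De Lellis, Otto and Westdickenberg \cite{DOW}; see also Panov \cite{Pan} for bounded solutions. Its last assertion is the Hopf--Lax formula, combined with the uniqueness of viscosity solutions \cite{CL}.

\begin{theorem}\label{TH-DOW}
Let $g$ be continuous on $(0,\infty)\times\R$, with $a=-\partial_yg\in L^4_{\rm loc}$. Assume that
$$
\partial_tg=\tfrac12a^2,\qquad\partial_t\big(\tfrac12a^2\big)+\partial_y\big(\tfrac13a^3\big)\leq0
$$
in the sense of distributions. Then $\phi=-g$ is a viscosity solution of $\partial_t\phi+\frac12(\partial_y\phi)^2=0$. If $g$ is bounded and uniformly continuous on $[s,t]\times\R$, then $g(t,y)=\max_{y'}\{g(s,y')-\frac{(y-y')^2}{2(t-s)}\}$.
\end{theorem}

We turn to the operator $\HL_t$ of Section \ref{S-decay}. It is clear that $\HL_tf\geq f$, that $\HL_tf$ is nondecreasing in $t$, and that $\HL_t(f_1+f_2)\leq\HL_{2t}f_1+\HL_{2t}f_2$.

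\begin{lemma}\label{LE-HL}
\begin{itemize}
\item[(i)] If $f$ is bounded and continuous, then $\HL_tf$ is locally Lipschitz continuous in $(t,y)$, and $\partial_t\HL_tf=8(\partial_y\HL_tf)^2$ almost everywhere. For each $t>0$ and almost every $y$,
$$
8t\,(\partial_y\HL_tf)^2\leq\min\big\{\sup f-\inf f,\ 2(\HL_{2t}f-\HL_tf)\big\}.
$$
\item[(ii)] If $f\geq0$ is Lipschitz continuous with compact support, then
$$
\int\HL_tf\leq\int f+32\sqrt t\int f^{1/2}|f'| .
$$
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $y'$ be a maximiser and set $p=(y-y')^2/(32t)$. Then $p\leq\sup f-\inf f$, which gives the Lipschitz continuity. Moreover $\HL_{2t}f(y)\geq\HL_tf(y)+p/2$. Whenever the derivatives exist, $t\,\partial_t\HL_tf=p$ and $8t(\partial_y\HL_tf)^2=p$.

$(ii)$ Suppose that $\HL_tf(y)>s\geq f(y)$ with $s>0$. Then there are $y'$ and an integer $i\geq0$ such that $2^is<f(y')\leq2^{i+1}s$ and $(y-y')^2<32tf(y')$. Hence $y$ lies within a distance $8\sqrt{2^ist}$ of the level set $\{f=2^is\}$. If $n(s)$ denotes the cardinality of $\{f=s\}$, we obtain
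$$
|\{\HL_tf>s\}|\leq|\{f>s\}|+16\sqrt t\sum_{i\geq0}\sqrt{2^is}\;n(2^is).
$$
We integrate in $s$ and use the coarea formula $\int_0^\infty\sqrt s\,n(s)\d s=\int f^{1/2}|f'|$.
\end{proof}

\section{A coercive interaction}\label{AP-alg}

This appendix contains the proof of Claim \ref{CL}.

\medskip\noindent{\bf Step 1: reduction to low densities.}
Let $\psi(\xi)=(\theta^2\xi^2-1)_+^3$ and $\tilde\psi=A\xi\psi$, with $A>0$. These pairs are already normalised. Write $\xi=u+sc/\theta$ and $\xi'=u+s'c/\theta$. A symmetrisation in \eqref{pairs} gives
$$
\Delta_2:=\eta_\psi q_{\tilde\psi}-\eta_{\tilde\psi}q_\psi=\frac{A\theta\rho^2}2\iint(\xi-\xi')^2\psi(\xi)\psi(\xi')\,\varpi({\rm d}s)\,\varpi({\rm d}s')\geq0 .
$$
If $\rho\geq1$ and $U\neq0$, the interval $[u-c/\theta,u+c/\theta]$ is not contained in $[-1/\theta,1/\theta]$, so that $\Delta_2>0$. All the pairs are continuous on the compact set $\K$. Taking $A$ large, it therefore suffices to find $\Delta_1$ such that
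\begin{equation}\label{goal}
\Delta_1\geq D/C\ \text{ near }U=0,\qquad\Delta_1>0\ \text{ for }0\leq\rho<1 .
\end{equation}

\noindent{\bf Step 2: computation of $\Delta_1$.}
Set $v=1/\rho$, $p(s)=s^{-\gamma}/\gamma$ and $\pi=p(1)-p(v)$, and define
$$
I_1=\int_1^vp(s)\d s,\quad I_2=\int_1^v\big(p(1)-p(s)\big)\d s,\quad I_3=\int_1^v\big(p(s)-p(v)\big)p(s)\d s .
$$
One has $\int s^2\d\varpi=\theta/\gamma$ and $\int s^4\d\varpi=3\theta^2/(\gamma(2\gamma-1))$. The normalised pairs generated by $\xi^2/2$ and $-\xi^3/6$ are thus
\begin{align*}
\eta_*&=\rho\big(\tfrac12u^2+I_2\big),&q_*&=u\eta_*-u\pi,\\
\eta_3&=\rho\big(uI_1-\tfrac16u^3\big),&q_3&=u\eta_3-\tfrac12u^2p(v)-I_3 .
\end{align*}
We take $\Delta_1=\eta_3q_*-\eta_*q_3$. With $\Pi=\frac23p(1)+\frac13p(v)>0$, this reads
\begin{equation}\label{D1}
v\Delta_1=\Pi\,\frac{u^4}4+\big(I_3+p(v)I_2-2\pi I_1\big)\frac{u^2}2+I_2I_3 .
\end{equation}
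Letting $v\to\infty$, we see that $\Delta_1=p(1)\int_1^\infty p^2>0$ at the vacuum.

For $v\neq1$, set $\zeta=p(v)/\pi=(v^\gamma-1)^{-1}$ and write $p(s)=\pi(\zeta+\tau)$. If $s$ is uniformly distributed between $1$ and $v$, then $\tau\in[0,1]$ has a density proportional to $|\zeta+\tau|^{-1-1/\gamma}$. Let $n_1$ and $n_2$ be its first two moments. Then
$$
\frac{I_1}{v-1}=\pi(\zeta+n_1),\qquad\frac{I_2}{v-1}=\pi(1-n_1),\qquad\frac{I_3}{v-1}=\pi^2(\zeta n_1+n_2).
$$
Completing the square in \eqref{D1}, we find
\begin{equation}\label{square}
v\Delta_1=\frac\Pi4\Big(u^2-(v-1)\pi\,\frac{\zeta+2n_1-n_2}{\zeta+2/3}\Big)^2+\frac{(v-1)^2\pi^4}{12\,\Pi}F(\zeta,n_2),
\end{equation}
where, omitting the dependence on $n_1$,
$$
F(\zeta,n_2)=4(3\zeta+2)(1-n_1)(\zeta n_1+n_2)-3(\zeta+2n_1-n_2)^2 .
$$
As a polynomial in $\zeta$,
\begin{equation}\label{poly}
\begin{split}
F={}&-3(1-2n_1)^2\zeta^2+\big(18n_2-4n_1-8n_1^2-12n_1n_2\big)\zeta\\
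&+8(1-n_1)n_2-3(2n_1-n_2)^2 .
\end{split}
\end{equation}

\noindent{\bf Step 3: states close to $U=0$.}
As $v\to1$, one has $1/\zeta=O(v-1)$ and $\pi=v-1+O((v-1)^2)$. Set $d=(1+1/\gamma)/12$. The density of $\tau$ is $1-12d(\tau-\frac12)/\zeta+O(\zeta^{-2})$, so that
$$
n_1=\frac12-\frac d\zeta+O(\zeta^{-2}),\qquad n_2=\frac13-\frac d\zeta+O(\zeta^{-2}).
$$
By \eqref{poly}, $F$ tends to $4d(1-3d)>0$. Hence \eqref{square} gives, near $U=0$,
$$
C\Delta_1\geq\big(u^2-(v-1)^2\big)^2+(v-1)^6 .
$$
The right hand side controls $|U|^6$. Since $u^2-(v-1)^2=\frac{16}{(\gamma+1)^2}ab+O(|U|^3)$, it also controls $a^2b^2$. This is the first part of \eqref{goal}.

\medskip\noindent{\bf Step 4: states with $0<\rho<1$.}
Here $\zeta>0$, and by \eqref{square} it suffices to show that $F(\zeta,n_2)>0$. The density of $\tau$ is convex and decreasing, so that $e:=1-2n_1>0$. We use two lower bounds on $n_2$.

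First, integrating the derivative of $\tau(1-\tau)(\zeta+\tau)^{-1/\gamma}$ over $[0,1]$ gives $e\zeta+n_1-2n_2=(n_1-n_2)/\gamma$. As $\gamma>1$ and $n_2\leq n_1$, we get $n_2\geq e\zeta$.

Second, a convex decreasing density on $[0,1]$ is a mixture of the uniform density and of the densities $2(l-\tau)_+/l^2$, $0<l\leq1$. Their pairs of moments are $(\frac12,\frac13)$ and $(\frac l3,\frac{l^2}6)$. They all lie on the graph of the convex function of $n_1$ defined by
$$
n_*=\tfrac32n_1^2\ \text{ if }n_1\leq\tfrac13,\qquad n_*=n_1-\tfrac16\ \text{ if }n_1\geq\tfrac13 .
$$
Jensen's inequality thus gives $n_2\geq n_*$.

Set $\zeta_*=n_*/e$. If $n_1\leq\frac13$, then
$$
F(0,n_*)=6n_1^3-\tfrac{27}4n_1^4>0,\qquad F(\zeta_*,n_*)=3n_1^4/e>0 .
$$
If $n_1\geq\frac13$, then $e\leq\frac13$ and
$$
F(0,n_*)=\tfrac43e-\tfrac{11}4e^2>0,\qquad F(\zeta_*,n_*)=\tfrac13(1-e-3e^2)>0 .
$$
Observe now that $F$ is increasing in its second argument on $[0,n_1]$, and concave in $\zeta$ by \eqref{poly}. If $\zeta\leq\zeta_*$, it follows that $F(\zeta,n_2)\geq F(\zeta,n_*)>0$. If $\zeta\geq\zeta_*$, then
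$$
F(\zeta,n_2)\geq F(\zeta,e\zeta)=4(\zeta+1)^2\Big[(1-n_1)^2\,\frac{\zeta(3\zeta+2)}{(\zeta+1)^2}-3n_1^2\Big].
$$
For fixed $n_1$, the bracket is increasing in $\zeta$ and positive at $\zeta_*$. Hence $F>0$ in both cases. This proves \eqref{goal} and Claim \ref{CL}.

\end{document}
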